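\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathsf T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sets avoiding unit distance in normed planes\\ and connectivity of difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a nonempty compact connected subset of the plane with
$\Gamma=-\Gamma$. A set $A\subseteq\R^2$ avoids $\Gamma$ if
$x-y\notin\Gamma$ for all $x,y\in A$. We prove that every measurable set
avoiding $\Gamma$ has upper density at most $1/4$. In particular, in every
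normed plane a measurable set without two points at distance one has upper
density at most $1/4$, and this constant is best possible. The bound was
known for the Euclidean norm, through the computer-assisted proof of a
conjecture of Erd\H{o}s, and for norms whose unit disc tiles the plane. Our
proof uses no computation. We deduce that if $A$ has upper density greater
than $1/4$, then $A-A$ contains paths from the origin to arbitrarily distant
points.

\medskip
\noindent\emph{Key words:} distance-avoiding set, normed plane, difference
set, independence ratio, signed hypercube
\end{abstract}

\section{Introduction}

A subset of a normed space \emph{avoids unit distance} if no two of its
points are at distance one. The \emph{upper density} of a measurable set
$A\subseteq\R^n$ is
\[
\bar\delta(A)=\limsup_{R\to\infty}\frac{\mu(A\cap[-R,R]^n)}{(2R)^n},
\]
where $\mu$ is Lebesgue measure. In the 1960s L.~Moser asked how dense a
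subset of the Euclidean plane can be if it avoids unit distance. Croft
\cite{Croft} found such a set of density $0.22936\ldots$, and Erd\H{o}s
\cite{Erdos} conjectured that the supremum is less than $1/4$. The upper
bounds $0.2791$, $0.2684$, $0.2588$ and $0.2544$ were obtained in
\cite{Szekely}, \cite{OV}, \cite{KMOR} and \cite{AM}, respectively. The value
$1/4$ was finally passed by means of a large linear program found by computer
search.

\begin{theorem}[Ambrus, Csisz\'arik, Matolcsi, Varga and Zs\'amboki
\cite{ACMVZ}]\label{euclid}
A measurable subset of the Euclidean plane that avoids unit distance has
upper density at most $0.2470$.
\end{theorem}

Moser's problem makes sense for any norm. For a convex body
$K=-K\subset\R^n$, let $m_1(K)$ be the supremum of the upper densities of the
measurable sets that avoid unit distance in the norm with unit ball $K$.
Bachoc and Robins conjectured that $m_1(K)=2^{-n}$ whenever $K$ tiles $\R^n$
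by translations (see \cite{BBMP}). This is known in the plane.

\begin{theorem}[Bachoc, Bellitto, Moustrou and P\^echer \cite{BBMP}]
\label{tile}
If $K$ is a parallelogram or a centrally symmetric convex hexagon, then
$m_1(K)=1/4$.
\end{theorem}

These two theorems leave open whether $m_1(K)\le1/4$ in every normed plane.
Their proofs are tied to the particular norms: the first averages over the
rotation group, and the second uses the lattice of the tiling. We answer the
question in a setting where convexity plays no role.

Call a set $\Gamma\subset\R^2$ a \emph{symmetric continuum} if
\begin{itemize}
\item[(a)] $\Gamma$ is nonempty and compact;
\item[(b)] $\Gamma$ is connected;
\item[(c)] $\Gamma=-\Gamma$.
\end{itemize}
A set $A\subseteq\R^2$ \emph{avoids} $\Gamma$ if the difference set
$A-A=\{x-y:x,y\in A\}$ is disjoint from $\Gamma$. Put
\[
m(\Gamma)=\sup\{\bar\delta(A): A\text{ is measurable and avoids }\Gamma\}.
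\]
We have two examples in mind.

\begin{example}\label{norm}
The unit circle $\partial K$ of a normed plane is a symmetric continuum, and
$m(\partial K)=m_1(K)$. Chilakamarri \cite{Chil} showed that the Moser
spindle, a graph with seven vertices and independence number two, can be
drawn with unit edges in every normed plane. This gives $m_1(K)\le2/7$. For
sets made of blocks of diameter less than one at mutual distances greater
than one, the bound $1/4$ follows from the Brunn--Minkowski argument of
Keleti, Matolcsi, de Oliveira Filho and Ruzsa \cite{KMOR}. A set avoiding
unit distance need not have such a block structure.
\end{example}

\begin{example}\label{curve}
If $C$ is a closed curve with nonzero winding number about the origin, then
$C\cup(-C)$ is a symmetric continuum (see Proposition \ref{closed}). This
covers the unit circles of asymmetric convex distance functions and the
boundaries of star bodies.
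\end{example}

We know of no published bound below $2/7$ that holds in all normed planes.

We shall prove that $m(\Gamma)\le1/4$ for every symmetric continuum
$\Gamma$. This is Theorem \ref{main} in the next section. In Section 3 we
derive from it a connectivity property of the difference sets of dense
subsets of $\R^2$ and $\Z^2$. In Section 4 we apply it to norms and to closed
curves, and conclude that the maximum of $m_1(K)$ over all normed planes is
exactly $1/4$.

\section{Sets avoiding a symmetric continuum}

For a finite graph $G$, let $V(G)$ be its vertex set and $\alpha(G)$ its
independence number. We write $[k]=\{1,\ldots,k\}$.

Our first tool is the averaging bound of Larman and Rogers \cite{LR}, whose
counterpart for finite vertex-transitive graphs is the No-Homomorphism Lemma
of Albertson and Collins \cite{AC}. We need it for maps that may fail to be
injective, so we include the proof.

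\begin{lemma}\label{average}
Let $B\subseteq\R^2$ be measurable and invariant under translation by
$N\Z^2$, where $N>0$. Let $G$ be a finite graph and let $\psi:V(G)\to\R^2$
satisfy $\psi(a)-\psi(b)\notin B-B$ for every edge $ab$ of $G$. Then
\[
\frac{\mu(B\cap[0,N)^2)}{N^2}\le\frac{\alpha(G)}{|V(G)|}.
\]
\end{lemma}

\begin{proof}
For each $x\in\R^2$ the set $\{a\in V(G):x+\psi(a)\in B\}$ is independent in
$G$. Hence $\sum_{a\in V(G)}\mathbf 1_B(x+\psi(a))\le\alpha(G)$. Integrate
this over $x\in[0,N)^2$.
\end{proof}

We shall apply the lemma to the following graphs. For $k\ge2$, the graph
$G_k$ has the $2^{k+1}$ vertices $(a,I)$, where $a\in\{0,1\}$ and
$I\subseteq[k]$. Its edges join
\begin{itemize}
\item[(E1)] $(0,I)$ and $(1,I)$;
\item[(E2)] $(a,I)$ and $(a,I\cup\{i\})$, where $i\in[k]\setminus I$;
\item[(E3)] $(a,I)$ and $(a,I\cup\{i,i+1\})$, where $1\le i<k$ and
$i,i+1\notin I$;
\item[(E4)] $(a,I\cup\{1\})$ and $(a,I\cup\{k\})$, where $1,k\notin I$;
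\item[(E5)] $(0,I)$ and $(1,I\cup\{1\})$, where $1\notin I$.
\end{itemize}
Thus $G_k$ consists of two linked copies of the $k$-cube. In each copy, every
square face spanned by two cyclically consecutive directions receives a
diagonal. For the pair of directions $k,1$ it is the other diagonal that is
used, so the cycle of directions closes with a twist. A related conjecture,
that an odd ring of triangles forces the ratio $1/4$ in the limit of
Cartesian powers, was made by Hahn, Hell and Poljak \cite{HHP}.

To bound $\alpha(G_k)$ we use the signed adjacency matrix of the cube and the
dimension count from Huang's proof of the sensitivity conjecture
\cite{Huang}. It is convenient to write the matrix in terms of the exterior
algebra, as in Karasev \cite{Karasev}.

Let $W$ be the real inner product space with orthonormal basis
$\{e_I:I\subseteq[k]\}$, and let $E$ be the identity operator on $W$. The
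\emph{support} of $v\in W$ is the set of all $I$ with $\ip{v}{e_I}\ne0$. For
$i\in[k]$ put $s_i(I)=(-1)^{|\{j\in I:\,j<i\}|}$, and define an operator
$c_i$ and its transpose by
\[
c_ie_I=\begin{cases}s_i(I)\,e_{I\cup\{i\}}&\text{if }i\notin I,\\
0&\text{if }i\in I,\end{cases}
\qquad
c_i^{\T}e_I=\begin{cases}0&\text{if }i\notin I,\\
s_i(I)\,e_{I\setminus\{i\}}&\text{if }i\in I.\end{cases}
\]
Set
\[
\mathcal C=\{c_1,\ldots,c_k,c_1^{\T},\ldots,c_k^{\T}\},\qquad
H=\sum_{i=1}^k(c_i+c_i^{\T}),\qquad \lambda=\sqrt k .
\]
The following properties are standard.

\begin{lemma}\label{clifford}
The operator $H$ is symmetric, and the following hold.
\begin{itemize}
\item[\rm(i)] $Hx+xH=E$ for every $x\in\mathcal C$.
\item[\rm(ii)] $Hxy-xyH=y-x$ for all $x,y\in\mathcal C$.
\item[\rm(iii)] $H^2=kE$, and the eigenspace of $H$ for the eigenvalue
$\lambda$ has dimension $2^{k-1}$.
\end{itemize}
\end{lemma}

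\begin{proof}
Symmetry is clear. Directly from the definition,
\[
c_i^2=(c_i^{\T})^2=0,\qquad c_ic_i^{\T}+c_i^{\T}c_i=E.
\]
If $i<j$, then adding or deleting $i$ reverses the sign $s_j(I)$, whereas
adding or deleting $j$ preserves $s_i(I)$. Hence each of $c_i,c_i^{\T}$
anticommutes with each of $c_j,c_j^{\T}$. These relations give (i). By (i),
\[
Hxy-xyH=(E-xH)y-x(E-Hy)=y-x,
\]
which is (ii). Summing (i) over all $x\in\mathcal C$ gives $2H^2=2kE$, so the
eigenvalues of $H$ are $\pm\lambda$. They have equal multiplicities because
$H$ has trace zero.
\end{proof}

\begin{lemma}\label{alpha}
For every $k\ge2$ we have $\alpha(G_k)\le2^{k-1}=\frac14|V(G_k)|$.
\end{lemma}

\begin{proof}
Suppose that $X$ is an independent set with $|X|>2^{k-1}$, and put
$X_a=\{I:(a,I)\in X\}$ for $a=0,1$. By (E1), $X_0$ and $X_1$ are disjoint.
The vectors supported in $X_0\cup X_1$ therefore form a subspace of $W$ of
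dimension greater than $2^{k-1}$. By Lemma \ref{clifford}(iii), this subspace
contains a vector $v\ne0$ with $Hv=\lambda v$. Write $v=f+g$, where $f$ is
supported in $X_0$ and $g$ in $X_1$.

We first show that
\begin{equation}\label{swap}
Hf=\lambda g,\qquad Hg=\lambda f.
\end{equation}
We have $\ip{f}{g}=0$, and (E2) gives $\ip{f}{Hf}=\ip{g}{Hg}=0$. Taking the
inner product of $Hv=\lambda v$ with $f$ and with $g$, we get
\[
\lambda\|f\|^2=\ip{f}{Hg}=\ip{g}{Hf}=\lambda\|g\|^2 .
\]
Since $H^2=kE$, it follows that
\[
\|Hf-\lambda g\|^2=k\|f\|^2-2\lambda\ip{g}{Hf}+k\|g\|^2=0 .
\]
This is the first equation of \eqref{swap}, and the second follows from
$Hv=\lambda v$.

By \eqref{swap} and Lemma \ref{clifford}(ii), for all $x,y\in\mathcal C$,
\begin{equation}\label{transfer}
\ip{g}{yf}-\ip{g}{xf}=\ip{Hg}{xyf}-\ip{g}{xyHf}
=\lambda\ip{f}{xyf}-\lambda\ip{g}{xyg}.
\end{equation}
Take $x=c_i$ and $y=c_{i+1}$, where $1\le i<k$. The operator $xy$ sends $e_I$
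to $\pm e_{I\cup\{i,i+1\}}$ if $i,i+1\notin I$, and kills all other basis
vectors. By (E3), both terms on the right of \eqref{transfer} vanish. Next
take $x=c_k$ and $y=c_1^{\T}$. Now $xy$ sends $e_{I\cup\{1\}}$ to
$\pm e_{I\cup\{k\}}$ if $1,k\notin I$, and kills all other basis vectors. By
(E4), both terms vanish again. Therefore
\[
\ip{g}{c_1f}=\ip{g}{c_2f}=\cdots=\ip{g}{c_kf}=\ip{g}{c_1^{\T}f}.
\]
The first of these numbers is zero by (E5), and hence so is the last. Lemma
\ref{clifford}(i) and \eqref{swap} now give
\[
\|f\|^2=\ip{Hf}{c_1f}+\ip{f}{c_1Hf}
=\lambda\ip{g}{c_1f}+\lambda\ip{g}{c_1^{\T}f}=0 .
\]
Thus $f=0$, and then $g=0$ by \eqref{swap}. This contradicts $v\ne0$.
\end{proof}

We next map some $G_k$ into the plane so that its edge vectors lie in a
prescribed neighbourhood of $\Gamma$. The idea is to move a triangle in small
steps until one of its sides is reversed. Chains of almost equilateral
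triangles were used in a similar way by Jel\'inek, Kyn\v{c}l, Stola\v{r} and
Valla \cite{JKSV} for two-colourings of the Euclidean plane.

\begin{lemma}\label{map}
Let $S=-S$ be an open subset of $\R^2\setminus\{0\}$ containing a symmetric
continuum $\Gamma$. Then there are an integer $k\ge2$ and a map
$\psi:V(G_k)\to\R^2$ such that the images of any two adjacent vertices differ
by an element of $S$.
\end{lemma}

\begin{proof}
Fix $w\in\Gamma$. The component of $S$ containing $\Gamma$ is open, so it
contains a path from $w$ to $-w$. This path followed by its negative is a
closed curve $\gamma$, whose image $C$ satisfies $C=-C\subset S$. Along each
half of $\gamma$ the argument changes by the same odd multiple of $\pi$.
Hence $\gamma$ has odd winding number about the origin.

We claim that for every $u\in C$ there is a $v\in C$ with $u+v\in C$. The
connected set $C+u$ contains the origin, because $-u\in C$. Choose $z\in C$
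with $\ip{z}{u}$ maximal. Then $C+u$ also contains $z+u$. This point lies in
an open half-plane disjoint from $C$, so $\gamma$ has winding number zero
about it. As the winding number is constant on connected sets disjoint from
$C$, the set $C+u$ must meet $C$. This proves the claim.

Since $C$ is compact, there is a $\rho>0$ such that every point at Euclidean
distance less than $\rho$ from $C$ belongs to $S$. Choose points
$w=w_1,w_2,\ldots,w_{h+1}=-w$ of $C$ such that consecutive points are at
distance less than $\rho$. For $j\in[h]$ choose $v_j\in C$ with
$w_j+v_j\in C$. Then also $v_j+w_{j+1}\in S$. Put $k=2h$ and
\[
(u_1,u_2,\ldots,u_k)=(w_1,v_1,w_2,v_2,\ldots,w_h,v_h).
\]
Since $w_{h+1}=-u_1$, we have
\begin{equation}\label{chain}
u_i\in S\quad(1\le i\le k),\qquad u_i+u_{i+1}\in S\quad(1\le i<k),\qquad
u_k-u_1\in S.
\end{equation}
Define
\[
\psi(a,I)=\sum_{i\in I}u_i-a(u_1+u_2).
\]
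Along edges of types (E1)--(E5), the value of $\psi$ changes by
\[
-(u_1+u_2),\qquad u_i,\qquad u_i+u_{i+1},\qquad u_k-u_1,\qquad -u_2,
\]
respectively. By \eqref{chain} and $S=-S$, these vectors and their negatives
all lie in $S$.
\end{proof}

We can now prove our main theorem. A neighbourhood of $\Gamma$ suffices
because a compact set that avoids $\Gamma$ also avoids some neighbourhood of
it. This reduction to periodic closed sets is a known device; for the
Euclidean norm see, for instance, Davies \cite[Section 8]{Davies}.

\begin{theorem}\label{main}
Let $\Gamma$ be a symmetric continuum contained in $[-r,r]^2$, and let
$A\subseteq\R^2$ be a measurable set avoiding $\Gamma$. Then
\begin{equation}\label{square}
\mu(A\cap Q)\le\frac{(\ell+r)^2}{4}
\end{equation}
for every axis-parallel square $Q$ of side $\ell$. Consequently,
\[
m(\Gamma)\le\frac14 .
\]
\end{theorem}

\begin{proof}
Let $F$ be a nonempty compact subset of $A\cap Q$, let $N>\ell+r$, and put
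$B=F+N\Z^2$. The set
\[
B-B=(F-F)+N\Z^2
\]
is closed and symmetric, and contains the origin. It is also disjoint from
$\Gamma$. Indeed, $F-F\subseteq A-A$, and for $0\ne z\in\Z^2$ every point of
$F-F+Nz$ has a coordinate of absolute value at least $N-\ell>r$.

Apply Lemma \ref{map} to $S=\R^2\setminus(B-B)$. We obtain a graph $G_k$ and
a map $\psi$ satisfying the hypothesis of Lemma \ref{average}. The translates
of $F$ that make up $B$ are disjoint, so Lemmas \ref{average} and \ref{alpha}
give
\[
\frac{\mu(F)}{N^2}\le\frac{\alpha(G_k)}{|V(G_k)|}\le\frac14 .
\]
Letting $N$ decrease to $\ell+r$ yields $\mu(F)\le(\ell+r)^2/4$. Inequality
\eqref{square} follows by the inner regularity of Lebesgue measure. Dividing
it by $\ell^2$ and letting $\ell\to\infty$ gives $\bar\delta(A)\le1/4$.
\end{proof}

The integer $k$ depends on $F$, and may tend to infinity as $F$ exhausts
$A\cap Q$. It is therefore essential that the ratio in Lemma \ref{alpha} does
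not depend on $k$.

\section{Connectivity of difference sets}

By Steinhaus's theorem, the difference set of a set of positive measure
contains a neighbourhood of the origin. The component of the origin may still
be bounded when the set has density $1/4$. For example, if
$A=(0,1)^2+2\Z^2$, then every component of $A-A$ is an open square. We show
that $1/4$ is the exact threshold.

We use the following fact from plane topology (see, e.g., \cite{Newman}).

\begin{theorem}\label{boundary}
If $M$ is a nonempty compact connected subset of $\R^2$, then the boundary of
the unbounded component of $\R^2\setminus M$ is connected.
\end{theorem}

\begin{theorem}\label{percolate}
Let $A\subseteq\R^2$ be measurable with $\bar\delta(A)>1/4$. Then $A-A$
contains an unbounded connected open set that contains the origin.
\end{theorem}

\begin{proof}
Put
\[
D=\{s\in\R^2:\mu(A\cap(A+s))>0\}.
\]
Then $0\in D=-D\subseteq A-A$. The set $D$ is open, because
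$s\mapsto\mu(A'\cap(A'+s))$ is continuous for every bounded measurable
$A'\subseteq A$. Let $U$ be the component of $D$ containing the origin. It is
open and symmetric. Suppose that it is bounded.

Let $\Gamma$ be the boundary of the unbounded component of
$\R^2\setminus\overline U$. By Theorem \ref{boundary}, $\Gamma$ is a
symmetric continuum. We have $\Gamma\subseteq\overline U\setminus U$, and $U$
is relatively closed in $D$, so $\Gamma\cap D=\emptyset$.

Let $A^*$ be the set of points of $A$ that are Lebesgue density points of
$A$. If $x,y\in A^*$, then $x$ is a density point of both $A$ and $A+(x-y)$,
whence $x-y\in D$. Thus $A^*$ avoids $\Gamma$. But $\mu(A\setminus A^*)=0$,
so $\bar\delta(A^*)>1/4$, contrary to Theorem \ref{main}.
\end{proof}

There is a discrete version, in which the example $2\Z^2$ shows that the
constant is again sharp.

\begin{corollary}
Let $X\subseteq\Z^2$ satisfy
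\[
\limsup_{R\to\infty}\frac{|X\cap[-R,R]^2|}{(2R)^2}>\frac14 .
\]
Then $X-X$ contains an infinite sequence of distinct points
$0=d_0,d_1,d_2,\ldots$ with $\|d_{i+1}-d_i\|_\infty=1$ for all $i$.
\end{corollary}

\begin{proof}
The set $A=X+(0,1)^2$ has upper density greater than $1/4$, and $A-A$ is the
union of the open squares $d+(-1,1)^2$ with $d\in X-X$. Two distinct squares
of this kind meet exactly when their centres are at $\ell_\infty$-distance
one. By Theorem \ref{percolate}, the square centred at the origin lies in an
infinite component of the intersection graph of the squares. This graph is
locally finite, so K\"onig's lemma gives the required sequence.
\end{proof}

\section{Sets avoiding some classical distances}

We now return to Examples \ref{norm} and \ref{curve}. Let $\delta_L(K)$
denote the largest density of a lattice packing of a convex disc $K$. The
lower bound in the first proposition is the usual packing construction (see
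\cite{BBMP}).

\begin{proposition}\label{planes}
For every convex body $K=-K\subset\R^2$,
\[
\frac{\delta_L(K)}4\le m_1(K)\le\frac14 .
\]
In particular, the maximum of $m_1(K)$ over all normed planes is $1/4$.
\end{proposition}

\begin{proof}
The upper bound is Theorem \ref{main} with $\Gamma=\partial K$. For the lower
bound, let $K+\Lambda$ be a densest lattice packing and put
$A=\frac12\operatorname{int}K+\Lambda$. Then $A$ has density $\delta_L(K)/4$,
and $A-A=\operatorname{int}K+\Lambda$ is disjoint from $\partial K$. The two
bounds coincide when $K$ is a parallelogram or a hexagon.
\end{proof}

Proposition \ref{planes} contains Theorem \ref{tile}. Tammela \cite{Tammela}
proved that $\delta_L(K)>0.892$ for every centrally symmetric convex disc, so
$0.223<m_1(K)\le0.25$ in every normed plane.

\begin{proposition}\label{closed}
Let $C$ be the image of a closed curve in $\R^2\setminus\{0\}$ with nonzero
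winding number about the origin. If $A$ is measurable and
$\bar\delta(A)>1/4$, then $x-y\in C$ for some $x,y\in A$.
\end{proposition}

\begin{proof}
We first check that $C$ meets $-C$. Suppose not, and let $p$ and $q$ be
points of $C$ of least and greatest Euclidean norm. The segment from $0$ to
$-p$ misses $C$, so the curve has nonzero winding number about $-p$. The ray
$\{-tq:t\ge1\}$ also misses $C$, so the winding number about $-q$ is zero.
This is impossible, since the connected set $-C$ contains both points and is
disjoint from $C$.

Hence $C\cup(-C)$ is a symmetric continuum, and by Theorem \ref{main} it
meets $A-A$. As $A-A$ is symmetric, it meets $C$.
\end{proof}

Because the estimate \eqref{square} is uniform, it also gives the bound
$2^{-n}$ for cylinders over planar unit discs.

\begin{proposition}
Let $K=-K\subset\R^2$ be a convex body and let $n\ge3$. Then
$m_1(K\times[-1,1]^{n-2})\le2^{-n}$.
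\end{proposition}

\begin{proof}
Let $A\subseteq\R^2\times\R^{n-2}$ be measurable and avoid unit distance. The
$2^{n-2}$ translates $A+(0,e)$, $e\in\{0,1\}^{n-2}$, are pairwise disjoint.
Let $A'$ be their union. If $(x,z),(x',z)\in A'$, then $A$ contains
$(x,z-e)$ and $(x',z-e')$ for some $e,e'\in\{0,1\}^{n-2}$. These two points
would be at distance one if $x-x'\in\partial K$. So every slice
$\{x:(x,z)\in A'\}$ avoids $\partial K$. Choose $r$ with
$K\subseteq[-r,r]^2$. By \eqref{square} and Fubini's theorem,
\begin{align*}
2^{n-2}\mu(A\cap[-R,R]^n)
&\le\mu\bigl(A'\cap([-R,R]^2\times[-R,R+1]^{n-2})\bigr)\\
&\le\tfrac14(2R+r)^2(2R+1)^{n-2}.
\end{align*}
Divide by $(2R)^n$ and let $R\to\infty$.
\end{proof}

Our argument does not give a strict inequality, and for the Euclidean norm
Theorem \ref{euclid} is stronger than Proposition \ref{planes}. We do not
know whether parallelograms and hexagons are the only unit discs with
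$m_1(K)=1/4$. Nor do we know whether $m_1(K)\le2^{-n}$ for every symmetric
convex body in dimension $n\ge3$, which would imply the conjecture of Bachoc
and Robins.

\begin{thebibliography}{99}

\bibitem{AC} M.O. Albertson, K.L. Collins, Homomorphisms of 3-chromatic
graphs, Discrete Math. 54 (1985) 127--132.

\bibitem{ACMVZ} G. Ambrus, A. Csisz\'arik, M. Matolcsi, D. Varga,
P. Zs\'amboki, The density of planar sets avoiding unit distances, Math.
Program. 207 (2024) 303--327.

\bibitem{AM} G. Ambrus, M. Matolcsi, Density estimates of 1-avoiding sets via
higher order correlations, Discrete Comput. Geom. 67 (2022) 1245--1256.

\bibitem{BBMP} C. Bachoc, T. Bellitto, P. Moustrou, A. P\^echer, On the
density of sets avoiding parallelohedron distance 1, Discrete Comput. Geom.
62 (2019) 497--524.

\bibitem{Chil} K.B. Chilakamarri, Unit-distance graphs in Minkowski metric
spaces, Geom. Dedicata 37 (1991) 345--356.

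\bibitem{Croft} H.T. Croft, Incidence incidents, Eureka 30 (1967) 22--26.

\bibitem{Davies} J. Davies, Measurable obstructions for unmeasurable
colourings, arXiv:2610.12301.

\bibitem{Erdos} P. Erd\H{o}s, Problems and results in combinatorial geometry,
Ann. New York Acad. Sci. 440 (1985) 1--11.

\bibitem{HHP} G. Hahn, P. Hell, S. Poljak, On the ultimate independence ratio
of a graph, European J. Combin. 16 (1995) 253--261.

\bibitem{Huang} H. Huang, Induced subgraphs of hypercubes and a proof of the
Sensitivity Conjecture, Ann. of Math. 190 (2019) 949--955.

\bibitem{JKSV} V. Jel\'inek, J. Kyn\v{c}l, R. Stola\v{r}, T. Valla,
Monochromatic triangles in two-colored plane, Combinatorica 29 (2009)
699--718.

\bibitem{Karasev} R. Karasev, Huang's theorem and the exterior algebra,
arXiv:1907.11175.

\bibitem{KMOR} T. Keleti, M. Matolcsi, F.M. de Oliveira Filho, I.Z. Ruzsa,
Better bounds for planar sets avoiding unit distances, Discrete Comput. Geom.
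55 (2016) 642--661.

\bibitem{LR} D.G. Larman, C.A. Rogers, The realization of distances within
sets in Euclidean space, Mathematika 19 (1972) 1--24.

\bibitem{Newman} M.H.A. Newman, Elements of the Topology of Plane Sets of
Points, second ed., Cambridge University Press, 1951.

\bibitem{OV} F.M. de Oliveira Filho, F. Vallentin, Fourier analysis, linear
programming, and densities of distance avoiding sets in $\R^n$, J. Eur. Math.
Soc. 12 (2010) 1417--1428.

\bibitem{Szekely} L.A. Sz\'ekely, Measurable chromatic number of geometric
graphs and sets without some distances in Euclidean space, Combinatorica 4
(1984) 213--218.

\bibitem{Tammela} P. Tammela, An estimate of the critical determinant of a
two-dimensional convex symmetric domain (in Russian), Izv. Vyssh. Uchebn.
Zaved. Mat. (1970), no. 12, 103--107.

\end{thebibliography}

\end{document}
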